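\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\diva}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\xx}{\mathsf x}
\newcommand{\yy}{\mathsf y}
\newcommand{\ww}{\mathsf w}
\newcommand{\hh}{\mathsf h}
\newcommand{\vv}{\mathsf v}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Quantitative Rayleigh inequality for clamped plates]{Sharp quantitative Rayleigh inequality for clamped plates in Euclidean and rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that geodesic balls of every volume minimize the fundamental tone of a clamped plate in $\R H^n$ for $n\ge5$, in $\C H^m$ for $m\ge4$, in $\mathbb HH^m$ for $m\geq 2$ and in $\mathbb OH^2$. In these spaces, and in $\R^n$ for $n\ne4$, the eigenvalue deficit controls the square of the Fraenkel asymmetry, which is the optimal power. For sets that are $L^1$-close to a ball, the same estimate holds in every Euclidean space and every rank one symmetric space of non-compact type. The proofs rest on the explicit spectrum of the Laplacian on geodesic spheres and need no free boundary regularity.
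\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivations}
The fundamental tone of a clamped plate occupying a measurable set $\Omega$ of finite volume $|\Omega|$ in a Riemannian manifold $M$ is
\[
\Gamma(\Omega):=\inf\bigl\{E(u):u\in H^2(M),\ \|u\|_{L^2}=1,\ u=0\text{ a.e. off }\Omega\bigr\},\qquad E(u):=\int_M|\Delta u|^2.
\]
For open sets this is at most the usual eigenvalue defined through $H^2_0(\Omega)$, and for balls the two agree. Our results therefore apply to both.

Rayleigh conjectured in 1877 that the disc minimizes $\Gamma$ for given area. Talenti \cite{T} bounded $\Gamma$ from below by a problem on two balls, and this led to proofs in $\R^2$ by Nadirashvili \cite{N} and in $\R^2$ and $\R^3$ by Ashbaugh and Benguria \cite{AB}; see also Bucur and Laugesen \cite{BL}. The two-ball bound is not sharp for $n\ge4$ \cite{AL}. The cases of $\R^4$ and $\R^5$ were recently obtained by Suragan \cite{Su} and by Dai, Sun and Zhang \cite{DSZ}, through a sharp comparison with the first Dirichlet eigenvalue. Optimality conditions for smooth minimizers were studied by Mohr \cite{Mo} and Leylekian \cite{Le}.

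We address two problems. The first is Rayleigh's problem in negative curvature. Krist\'aly \cite{Kr} solved it on Cartan--Hadamard manifolds of dimension two and three, under a bound on the volume. He asked whether the inequality holds for arbitrarily large domains in dimension $n\geq4$. To our knowledge this was open even in $\R H^n$, and no sharp result was available in the other rank one spaces.

The second problem is stability: does $\Gamma(\Omega)-\Gamma(B)$ control the square of the Fraenkel asymmetry
\[
\alpha(\Omega):=\inf\{|\Omega\triangle B|:B\text{ a geodesic ball},\ |B|=|\Omega|\}\,?
\]
For membranes this is a theorem of Brasco, De Philippis and Velichkov \cite{BDV}, who reduce to nearly spherical sets by means of the regularity theory for second order free boundary problems. For plates in $\R^4$ and $\R^5$ one can combine their theorem with the comparison of \cite{Su,DSZ}. We know of no such estimate in the remaining cases, the plane included.

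Our starting point is the work of Silini \cite{Si}, who extended Fuglede's stability estimate for the perimeter \cite{F} to rank one symmetric spaces. His idea is to diagonalize a second order expansion by means of the Hopf fibration of geodesic spheres. The first eigenvalue of a sphere is minus the derivative of its mean curvature, so the first harmonics are neutral. They are removed by a choice of center, and the spectral gap controls all the higher ones.

We use this idea twice. In Section \ref{sec:local} the spectral gap makes the second variation of $\Gamma$ positive. An analysis along geodesic rays then shows that this second variation governs arbitrary measurable perturbations, so that a compactness argument in the style of Bianchi and Egnell \cite{BE} applies. In Section \ref{sec:global} we expand around an unknown minimizer instead. We let the isometries of the hyperbolic space act on every geodesic sphere as they act on the sphere at infinity, and we show, harmonic by harmonic, that this lowers $E$ on average.

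Summing second variations over such a family of fields is a classical device, see Lawson and Simons \cite{LS} and Frank and Lieb \cite{FL}. The argument closest to ours is Kalaj's proof of the Gromov--Ros isoperimetric conjecture \cite{Ka}. Like ours, it is centered at a geometric median, but it deforms along rays rather than along spheres.

\subsection{Main results}
Throughout, $M$ is $\R^n$ or a rank one symmetric space of non-compact type, of dimension $n\ge2$, and $B$ is a geodesic ball of volume $v$.

\begin{theorem}\label{thm:main}
Let $M$ be one of
\[
\R^n\ (n\ne4),\quad \R H^n\ (n\ge5),\quad \C H^m\ (m\ge4),\quad \mathbb HH^m\ (m\ge2),\quad \mathbb OH^2.
\]
For every $v>0$ there is $c=c(M,v)>0$ such that all measurable $\Omega\subset M$ of volume $v$ satisfy
\begin{equation}\label{eq:main}
\Gamma(\Omega)\ge\Gamma(B)+c\,\alpha(\Omega)^2.
\end{equation}
In particular, up to null sets, geodesic balls are the only minimizers.
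\end{theorem}

This follows from a local and a global statement. The local one has no restriction on the dimension.

\begin{theorem}\label{thm:local}
For every $M$ and $v>0$ there are $\varepsilon,c>0$ such that \eqref{eq:main} holds for all measurable $\Omega$ with $|\Omega|=v$ and $\alpha(\Omega)\le\varepsilon$.
\end{theorem}

\begin{theorem}\label{thm:global}
Let $M$ be as in Theorem \ref{thm:main}. For every $v>0$,
\[
\Gamma_*(v):=\inf\{E(u):u\in H^2(M),\ \|u\|_{L^2}=1,\ |\{u\ne0\}|\le v\}=\Gamma(B),
\]
and every minimizer is a first eigenfunction of a ball of volume $v$.
\end{theorem}

For $\R^2$ and $\R^3$ we deduce Theorem \ref{thm:global} from \cite{AB}. In all other cases we prove it directly.

\begin{remark}
The exponent in \eqref{eq:main} cannot be lowered. Along a smooth volume preserving deformation $\Omega_t$ of $B$ whose initial velocity is a second harmonic, $\alpha(\Omega_t)$ is of order $|t|$, while the simple eigenvalue $\Gamma(\Omega_t)$ is smooth in $t$ and minimal at $t=0$.
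\end{remark}

\begin{remark}
In $\R^4$, $\R H^2$, $\R H^3$, $\R H^4$, $\C H^2$ and $\C H^3$ we prove only the local statement. We answer Krist\'aly's question for the model spaces $\R H^n$, $n\ge5$, and not for general Cartan--Hadamard manifolds.
\end{remark}

\section{Preliminaries}
We write $\|\cdot\|$ for $L^2$-norms. The constants in $C$, $O(\cdot)$ and $\lesssim$ depend only on $M$ and $v$.

\subsection{The spectrum of geodesic spheres}
If $M=\mathbb KH^m$, $m\ge2$, let $d=\dim_\R\mathbb K$. If $M=\R^n$, let $d=1$. Put
\[
p:=n-d,\qquad e:=d-1,\qquad Q:=p+2e.
\]
Fix $o\in M$ and polar coordinates $(r,\theta)\in(0,\infty)\times S^{n-1}$. The tangent bundle of the round sphere $S^{n-1}$ splits into the $e$-dimensional distribution $V$ tangent to the Hopf fibres, which are great spheres, and its $p$-dimensional orthogonal complement $H$. The metric of $M$ is $dr^2+a^{-1}g_H+b^{-1}g_V$, where
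\[
a=\sinh^{-2}r,\qquad b=\kappa a,\qquad\kappa=\cosh^{-2}r,
\]
and $a=r^{-2}$, $\kappa=1$ in the flat case. On the round sphere set $L_H=-\diva\nabla^H$ and $L_V=-\diva\nabla^V$. The latter is the nonnegative Laplacian of the fibres. Then
\[
\Delta=\Delta_r-L,\qquad\Delta_r=\partial_r^2+h\partial_r,\qquad L=aL_H+bL_V,
\]
where $h=(n-1)\coth r+e\tanh r$, or $h=(n-1)/r$ in the flat case.

By \cite[Theorem A]{BLP}, the spherical harmonics of degree $l$ split into joint eigenspaces $\mathcal Y_{l,q}$, with $0\le q\le l$ and $l-q$ even, on which
\[
L_H=\mu:=(l-q)(l+q+n-2)+pq,\qquad L_V=\nu:=q(q+d-2).
\]
If $d=1$, then $q\in\{0,1\}$ is the parity of $l$ and $\nu=0$. The coordinates $\theta_i$ span $\mathcal Y_{1,1}$. Let $\Lambda(r)=a\mu+b\nu$ be the eigenvalue of $L$ on $\mathcal Y_{l,q}$, and let $\Lambda_1$ be its value for $l=1$. Then
\begin{equation}\label{eq:gap}
\Lambda_1=pa+eb=-h',\qquad\Lambda>\Lambda_1\quad\text{for all }l\ge2,\ r>0.
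\end{equation}
Indeed, for $l\ge2$ either $q\ge1$, and then $\mu>p$ and $\nu\ge e$, or $q=0$, and then $\mu\ge2n$. These are the two facts exploited in \cite{Si}. Since $\mu\ge pq$ and $\nu\le eq^2$, we also have
\begin{equation}\label{eq:numu}
\nu\le e\mu^2/p^2.
\end{equation}

\subsection{Sobolev functions and the radial ground state}
By Bochner's formula, $\|\Delta u\|+\|u\|$ is an equivalent norm on $H^2(M)$. If $u\in H^2(M)$ vanishes off a set of finite volume, then so do $\nabla u$ and $\nabla^2u$ almost everywhere, and $\int\Delta u=0$. Let $\bar p=2+4/n$, a subcritical exponent. Summing the Sobolev inequality over a cover by unit balls with bounded overlap, as in \cite{Li}, gives
\begin{equation}\label{eq:sob}
\|u\|_{L^{\bar p}}^{\bar p}\lesssim\sup_{x\in M}\|u\|_{L^{\bar p}(B(x,1))}^{\bar p-2}\|u\|_{H^1}^2\lesssim\|u\|_{H^1}^{\bar p}.
\end{equation}
In particular, a bounded sequence in $H^1$ cannot keep $L^2$-mass on sets whose volume tends to zero.

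We often replace $r$ by $y=|B(o,r)|$. The volume element becomes $dy\,d\sigma$, where $\sigma$ is the uniform probability on $S^{n-1}$. The area $I(y)$ of $\partial B(o,r)$ is strictly increasing. The \emph{flux} of a function $u$ is
\[
F:=-I\partial_ru=-I^2\partial_yu,\qquad\text{so that}\qquad\partial_yF=-\Delta_ru.
\]
Let $B=B(o,R)$. Radial functions $u\in H_0^2(B)$ correspond bijectively to fluxes $F\in H_0^1(0,v)$, through $u(y)=\int_y^vF/I^2$, and $E(u)=\int(\partial_yF)^2$.

\begin{lemma}\label{lem:U}
The minimum $\Gamma_0$ of $E$ over radial $u\in H_0^2(B)$ with $\|u\|=1$ is attained exactly at two functions $\pm U$. The function $U$ is smooth on $\overline B$, solves $\Delta^2U=\Gamma_0U$, and satisfies $\partial_rU<0<\partial_r\Delta U$ on $(0,R)$. Moreover
\[
\gamma:=\Delta U(R)>0,\qquad\zeta:=\partial_r\Delta U(R)/\gamma>0.
\]
\end{lemma}
\begin{proof}
Minimizers exist, solve the equation and are smooth. If one has flux $F$, then the function $U$ with flux $|F|$ is again a minimizer, and it is nonnegative and nonincreasing. Hence $I\partial_r\Delta U=\Gamma_0\int_{B(o,r)}U>0$. Since $\int_B\Delta U=0$, we get $\gamma>0$ and $|F|=-\int_{B(o,r)}\Delta U>0$ for $0<r<R$. Thus every minimizer has a sign, and no two of them are orthogonal.
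\end{proof}

We extend $U$ by zero and denote its flux by $F_U$.

\section{Strong stability under $L^1$-perturbations}\label{sec:local}
\subsection{The second variation}
For $\eta\in H^2(B)\cap H_0^1(B)$ define
\[
\mathcal S(\eta):=\int_B\bigl(|\Delta\eta|^2-\Gamma_0\eta^2\bigr)-\zeta\int_{\partial B}(\partial_r\eta)^2.
\]

\begin{proposition}\label{prop:S}
If $\int_{\partial B}\partial_r\eta=0$, then $\mathcal S(\eta)\ge0$, and equality holds only on the span of $U$ and the functions $\theta_i\partial_rU$. Consequently $\Gamma(B)=\Gamma_0$, and this eigenvalue is simple.
\end{proposition}
\begin{proof}
The form splits along spherical harmonics. The radial part of $\eta$ lies in $H_0^2(B)$ and is covered by Lemma \ref{lem:U}. Consider then $\eta=f(r)Y\ne0$, with $Y\in\mathcal Y_{l,q}$ normalized and $l\ge1$. Set
\[
P:=(\Lambda-\Delta_r)f,\qquad\mathcal K(f):=\Gamma_0\int_0^vf^2\,dy+\zeta I(v)\,\partial_rf(R)^2,
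\]
so that $\mathcal S(\eta)=\|P\|^2-\mathcal K(f)$.

Let $\tilde f\theta_1\in H^1_0(B)$ solve $-\Delta(\tilde f\theta_1)=|P|\theta_1$, that is $(\Lambda_1-\Delta_r)\tilde f=|P|$. By the maximum principle $\tilde f>0$ on $(0,R)$, and by \eqref{eq:gap}
\[
(\Lambda-\Delta_r)(\tilde f\pm f)=|P|\pm P+(\Lambda-\Lambda_1)\tilde f\ge0.
\]
Testing with the negative parts gives $|f|\le\tilde f$, and so $|\partial_rf(R)|\le|\partial_r\tilde f(R)|$. Therefore $\mathcal K(f)\le\mathcal K(\tilde f)$. Equality forces $f=\pm\tilde f$, hence $l=1$ and $P$ of one sign.

It remains to treat $l=1$. By compactness, $\mathcal K(f)/\|P\|^2$ attains its maximum $k$, and we have just seen that $P$ has a sign for every maximizer. Since $\Lambda_1=-h'$, we have $\partial_r\Delta_r=(\Delta_r-\Lambda_1)\partial_r$. Thus $f_0=-\partial_rU$ has $P_0=\partial_r\Delta U>0$, and
\[
(\Lambda_1-\Delta_r)P_0=\Gamma_0f_0,\qquad P_0(R)=\zeta\gamma=-\zeta\,\partial_rf_0(R).
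\]
Green's formula now gives $\int P_0P=\mathcal K(f_0,f)$ for every $f$. For a maximizer the right side equals $k\int P_0P$, and $\int P_0P\ne0$. So $k=1$ and $f_0$ is a maximizer. It is the only one up to a factor, since no maximizer has $P\perp P_0$.

Finally, $\mathcal S(\eta)=E(\eta)-\Gamma_0\|\eta\|^2$ on $H_0^2(B)$, and no nontrivial combination of the $\theta_i\partial_rU$ lies in $H_0^2(B)$, because $\gamma>0$.
\end{proof}

\subsection{Estimates along rays}
In this subsection $|\Omega|=v$, and $u\in H^2(M)$ vanishes off $\Omega$ and has $\|u\|=1$. Define
\[
w:=u-U,\qquad\varphi:=-\Delta w+\gamma(\chi_\Omega-\chi_B),\qquad D^2:=\|\varphi\|^2+\|w\|^2.
\]
The characteristic functions cancel the jump of the Laplacian at the free boundary. This makes $D$, unlike $\|w\|_{H^2}$, of first order in a smooth perturbation. Let $G:=(\gamma-\Delta U)\chi_B\ge0$. As $y\uparrow v$,
\begin{equation}\label{eq:taylor}
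G=\frac{\zeta\gamma}{I(v)}(v-y)+O((v-y)^2),\qquad F_U=\gamma(v-y)+O((v-y)^2).
\end{equation}

\begin{lemma}\label{lem:id}
We have
\[
E(u)-\Gamma_0=\|\varphi\|^2-\Gamma_0\|w\|^2-2\zeta\gamma\int_{\partial B}u-2\gamma\int_{B\setminus\Omega}G.
\]
\end{lemma}
\begin{proof}
Since $G+\varphi=\gamma\chi_\Omega-\Delta u$ and $\int_\Omega\Delta u=0$, we have $\|G+\varphi\|^2=E(u)+\gamma^2v$. Likewise $\|G\|^2=\Gamma_0+\gamma^2v$. Hence $E(u)-\Gamma_0=\|\varphi\|^2+2\int G\varphi$. Green's formula on $B$ gives
\[
\int G\varphi=\Gamma_0\int Uw-\zeta\gamma\int_{\partial B}u-\gamma\int_{B\setminus\Omega}G,
\]
and $2\int Uw=-\|w\|^2$.
\end{proof}

\begin{lemma}\label{lem:split}
We have $\|Lu\|_{L^2(\{y>v/4\})}\lesssim D$.
\end{lemma}
\begin{proof}
Let $0\le\xi\le1$ be smooth and radial, zero near $o$ and equal to one for $y\ge v/4$. The function $Lu=Lw$ vanishes off $\Omega$ and has mean zero on almost every sphere. It is therefore orthogonal to $\xi^4\chi_\Omega$ and to $\xi^4\chi_B$, so
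\[
\int\xi^4\varphi\,Lw=\|\xi^2Lw\|^2-\int\xi^4\Delta_rw\,Lw.
\]
We have $|\Delta_r(\xi^4\Lambda)|\lesssim\xi^2\Lambda$ uniformly in $(l,q)$. For a smooth compactly supported mode $fY$ this gives
\[
-\int\xi^4\Lambda f\Delta_rf=\int\xi^4\Lambda(\partial_rf)^2-\frac12\int f^2\Delta_r(\xi^4\Lambda)\ge-C\int\xi^2\Lambda f^2.
\]
By summation and density, $-\int\xi^4\Delta_rw\,Lw\ge-C\|\xi^2Lw\|\|w\|$. Thus $\|\xi^2Lw\|\le\|\varphi\|+C\|w\|$.
\end{proof}

Set $\tilde\varphi:=\varphi-Lu$ and
\[
\rho(\theta)^2:=\int_{v/4}^\infty(\tilde\varphi^2+w^2)\,dy,\qquad\text{so that}\qquad\int\rho^2\,d\sigma\lesssim D^2.
\]
For almost every $\theta$, the section $S=\{y:(y,\theta)\in\Omega\}$ has finite length and $u(\cdot,\theta)\in H^2_{\rm loc}(0,\infty)$. The function $u$, its flux $F$ and $\partial_yF$ vanish almost everywhere off $S$. With $f:=F-F_U$ we have
\begin{equation}\label{eq:ode}
\partial_yF=G+\tilde\varphi-\gamma\chi_S,\qquad\partial_yf=\tilde\varphi+\gamma(\chi_{(0,v)}-\chi_S).
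\end{equation}
On each such ray define
\begin{gather*}
\ell_+:=|S\setminus(0,v)|,\qquad\ell_-:=|(v/2,v)\setminus S|,\qquad\psi(y):=f(v/2)+\int_{v/2}^y\tilde\varphi,\\
\beta:=2\zeta\gamma I(v)\,u|_{y=v}+2\gamma\int_{(v/2,v)\setminus S}G\,dy.
\end{gather*}
The next lemma is what replaces regularity theory.

\begin{lemma}\label{lem:ray}
On almost every ray,
\begin{equation}\label{eq:ray1}
\ell_+\lesssim\rho+\rho^2,\qquad\int_v^\infty|u|\,dy\lesssim\rho^2.
\end{equation}
There is $\rho_0=\rho_0(M,v)>0$ such that, if $\rho\le\rho_0$, then $f=\psi$ on $[v/2,v-C\rho]$ and
\begin{equation}\label{eq:ray2}
\gamma(\ell_+-\ell_-)=\psi(v)+O(\rho^{3/2}),\qquad\beta\le\frac{\zeta}{I(v)}\psi(v)^2+C\rho^{5/2}.
\end{equation}
\end{lemma}
\begin{proof}
On $(v,\infty)$ the function $\tilde\varphi$ vanishes off $S$. Integrating \eqref{eq:ode} over $(v/2,v)$ and over $(v,\infty)$, we get
\begin{equation}\label{eq:Fv}
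\psi(v)+\gamma\ell_-=F(v)=\gamma\ell_++O(\rho\,\ell_+^{1/2}).
\end{equation}
In $L^2(v/4,v)$ we have $\|w\|\le\rho$ and $\|\partial_yf\|\lesssim1+\rho$, so $|F(v)|\lesssim1+\rho$ by interpolation. Hence $\ell_+\lesssim1+\rho^2$. As $\int_v^\infty|u|\le\rho\,\ell_+^{1/2}$, this proves \eqref{eq:ray1} for $\rho\ge\rho_0$, whichever $\rho_0$ we fix. From now on $\rho$ is small.

\emph{Inside the ball.} On $(v/4,v)$ we have $-\partial_y(I^2\partial_yw)=\tilde\varphi+\gamma(1-\chi_S)$, and $w=-U\le0$ off $S$. Testing with $w$ times the square of a cut-off gives $\|w\|_{H^1(v/3,v/2)}\lesssim\rho$. Hence $u>0$ on $[v/3,v/2]$, and so $\partial_yf=\tilde\varphi$ there. It follows that $|f(v/2)|\lesssim\rho$ and $|\psi|\lesssim\rho$ on $[v/2,v]$.

Let $v-t$ be the essential infimum of $(v/2,v)\setminus S$, with $t=0$ if this set is null. Then $f=\psi$ on $[v/2,v-t]$. If $t=0$, we have $F(v)=\psi(v)$. If $t>0$, then $F(v-t)=0$ by continuity, so $F_U(v-t)=-\psi(v-t)$. Since $F_U\gtrsim v-y$ on $[v/2,v]$, we obtain $\ell_-\le t\lesssim\rho$. Then \eqref{eq:taylor} and \eqref{eq:ode} yield
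\[
\gamma t=-\psi(v)+O(\rho^{3/2}),\qquad F(v)\le\int_{v-t}^v(G+\tilde\varphi)\lesssim\rho^{3/2}.
\]
In both cases, writing $F_+=\max\{F,0\}$,
\begin{equation}\label{eq:both}
F_+(v)^2+\gamma^2t^2\le\psi(v)^2+C\rho^{5/2}.
\end{equation}

\emph{Outside the ball.} Now \eqref{eq:Fv} gives $\ell_+\lesssim\rho$ and the first part of \eqref{eq:ray2}. By \eqref{eq:ode}, on $[v,\infty)$ we have $|F|\lesssim\rho$, and hence $|u|=|\int_y^\infty F/I^2|\lesssim\rho^2$. This proves \eqref{eq:ray1}. Multiplying \eqref{eq:ode} by $F_+$ and integrating over $(v,\infty)$, we find
\[
2\gamma I(v)^2u|_{y=v}\le2\gamma\int_v^\infty F_+=F_+(v)^2+2\int_v^\infty\tilde\varphi F_+\le F_+(v)^2+C\rho^{5/2}.
\]
By \eqref{eq:taylor}, $2\gamma\int_{v-t}^vG=\zeta\gamma^2t^2/I(v)+O(\rho^3)$. Together with \eqref{eq:both}, these two estimates give the bound on $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
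If the statement fails, there are sets $\Omega_j$ of volume $v$ with $|\Omega_j\triangle B|\to0$, and normalized $u_j\in H^2(M)$ vanishing off $\Omega_j$, such that
\begin{equation}\label{eq:contra}
E(u_j)-\Gamma_0<\alpha(\Omega_j)^2/j.
\end{equation}
We pass to subsequences freely. By \eqref{eq:sob} and Rellich's theorem, $u_j$ converges in $L^2$ to a normalized element of $H^2_0(B)$ with energy at most $\Gamma_0$. By Proposition \ref{prop:S} we may assume that the limit is $U$.

\emph{Step 1: the center.} Among the translates of $U$, choose one closest to $u_j$ in $L^2$. Its center tends to $o$, and we move it to $o$ by an isometry. We still have $|\Omega_j\triangle B|\to0$ and $u_j\to U$ in $L^2$. The convergence holds in $H^2$ too, since the energies converge. Dropping the index $j$, we have
\begin{equation}\label{eq:orth}
\int w\,\theta_i\partial_rU=0,\qquad2\int wU=-\|w\|^2,\qquad D\to0.
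\end{equation}
Also $D>0$, since otherwise $u=U$ and $\Omega=B$, against \eqref{eq:contra}.

\emph{Step 2: compactness.} Integrating \eqref{eq:ray1} in $\theta$, and using $w\le0$ on $B\setminus\Omega$, we get
\begin{equation}\label{eq:AD}
|\Omega\triangle B|=2\int\ell_+\,d\sigma\lesssim D,\qquad
\|\nabla w\|^2\le\int w\varphi+\gamma\int_{\Omega\setminus B}|u|\lesssim D^2.
\end{equation}
So $w/D$ converges weakly in $H^1(M)$ to some $\eta$. Outside $B$ it is carried by $\Omega\setminus B$. By \eqref{eq:sob}, the convergence is thus strong in $L^2(M)$, and $\eta\in H^1_0(B)$. By compactness of the trace, $\|u\|_{L^2(\partial B)}=o(D)$.

Since $|w|=U$ on $B\setminus\Omega$, Chebyshev's inequality and \eqref{eq:sob} give, for each fixed $s>0$,
\begin{equation}\label{eq:holes}
|\{y<v-s\}\setminus\Omega|\le C_sD^{\bar p}=o(D^2).
\end{equation}
Hence in $B$ the distribution $-\Delta\eta$ is the weak limit of $\varphi/D$. Therefore $\eta\in H^2(B)$ and
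\begin{equation}\label{eq:lsc}
\int_B|\Delta\eta|^2\le\lim\|\varphi\|^2/D^2=1-\|\eta\|^2.
\end{equation}

\emph{Step 3: bad rays.} For fixed $\tau>0$, the set $Z=\{\rho>\tau\}$ has $\sigma(Z)\lesssim D^2/\tau^2$. We claim that
\begin{equation}\label{eq:bad}
\sigma(Z)\to0,\qquad\int_Z(\ell_++\ell_-)\,d\sigma=o(D),\qquad\int_Z|\beta|\,d\sigma=o(D^2).
\end{equation}
The second relation follows from \eqref{eq:ray1} and $\ell_-\le v$. In the third, the first term of $\beta$ contributes at most $C\sigma(Z)^{1/2}\|u\|_{L^2(\partial B)}=o(D^2)$. By \eqref{eq:holes} and \eqref{eq:taylor}, the other term contributes at most $o(D^2)+Cs^2\sigma(Z)$, for every $s>0$. By a diagonal argument, \eqref{eq:bad} remains true for some thresholds $\tau=\tau_j\to0$, which we now fix.

\emph{Step 4: good rays.} We claim that
\begin{equation}\label{eq:good}
D^{-1}\psi(v)(1-\chi_Z)\to-I(v)\,\partial_r\eta(R,\cdot)\qquad\text{in }L^2(\sigma).
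\end{equation}
Let $k_s$ be a smooth probability density supported in $(v-2s,v-s)$, with $s$ small. For large $j$ and $\theta\notin Z$, Lemma \ref{lem:ray} gives $f=\psi$ on this interval, so $|\psi(v)-\int k_sf\,dy|\le\sqrt{2s}\,\rho$. Moreover, in $L^2(\sigma)$,
\[
D^{-1}\int k_sf\,dy=\int\partial_y(I^2k_s)\frac wD\,dy\to-\int k_sI\,\partial_r\eta\,dy.
\]
As $\eta\in H^2(B)$, letting $s\to0$ proves \eqref{eq:good}.

\emph{Step 5: conclusion.} Since $|\Omega|=v$, \eqref{eq:holes} gives $\int(\ell_+-\ell_-)\,d\sigma=o(D^2)$. By \eqref{eq:ray2}, \eqref{eq:bad} and \eqref{eq:good}, it follows that $\int_{\partial B}\partial_r\eta=0$. Inserting the same four relations in Lemma \ref{lem:id}, we obtain
\[
\liminf\frac{E(u)-\Gamma_0}{D^2}\ge\Bigl(1-\|\eta\|^2-\int_B|\Delta\eta|^2\Bigr)+\mathcal S(\eta).
\]
If $\eta=0$, the right side equals one. Otherwise it is positive by \eqref{eq:lsc} and Proposition \ref{prop:S}, because \eqref{eq:orth} makes $\eta$ orthogonal to $U$ and to all $\theta_i\partial_rU$. But the left side is nonpositive by \eqref{eq:contra} and \eqref{eq:AD}, a contradiction.
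\end{proof}

\section{Minimality of balls for all volumes}\label{sec:global}
\subsection{The boundary action on geodesic spheres}
In this subsection $M$ is one of the spaces of Theorem \ref{thm:main} other than $\R^2$ and $\R^3$. Equivalently,
\begin{equation}\label{eq:range}
d=1\text{ and }n\ge5,\qquad\text{or}\qquad d\ge2\text{ and }Q\ge8.
\end{equation}
Let $\mathsf G$ be the identity component of the isometry group of $M$, or of $\R H^n$ if $M=\R^n$, and let $\mathsf K$ be the stabilizer of the base point. The group $\mathsf G$ acts smoothly on the sphere at infinity $S^{n-1}$. For $z\in\R^n$, let $g_z\in\mathsf G$ be the transvection with initial velocity $z$. By the Jacobi equation, the Killing field of the $i$-th coordinate transvection is
\[
\theta_i\partial_r+\coth r\,\nabla^H\theta_i+2\coth2r\,\nabla^V\theta_i.
\]
Its action at infinity is therefore generated by $X_i:=\nabla^H\theta_i+2\nabla^V\theta_i$. We have
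\begin{equation}\label{eq:X}
\diva X_i=-Q\theta_i,\qquad\sum_i\theta_iX_i=0,\qquad\sum_iX_i^2=-L_H-4L_V,
\end{equation}
where the last identity follows from $\sum_iX_i^2Y=\diva\sum_i(X_iY)X_i$.

For a function $u$ on $M$, let $\bar u$ be its mean over spheres centered at $o$, and put
\[
u^g(r,\theta):=u(r,g\theta),\qquad\osc(u):=\int_Ma\,|\partial_r(u-\bar u)|^2.
\]

\begin{proposition}\label{prop:trace}
For $u\in C_c^\infty(M\setminus\{o\})$,
\[
\mathcal T(u):=\sum_i\int\bigl(|\Delta X_iu|^2+\Delta u\,\Delta X_i^2u\bigr)\le-\osc(u).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: moments.} Fix $Y\in\mathcal Y_{l,q}$ and set $\lambda=\mu+\nu=l(l+n-2)$. Consider the commuting self-adjoint operators
\[
\xx=L_H+L_V-\lambda-(n-1),\qquad\yy=L_V-\nu-e.
\]
By the product rule,
\[
\xx(\theta_iY)=-2\nabla\theta_i\cdot\nabla Y,\quad\yy(\theta_iY)=-2\nabla^V\theta_i\cdot\nabla Y,\quad X_iY=-\tfrac12(\xx+\yy)(\theta_iY).
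\]
Multiplication by $\theta_i$ shifts the degree of a harmonic by $\pm1$, both on $S^{n-1}$ and on each fibre. On the components of $\theta_iY$, therefore, $\xx\in\{2l,-2(l+n-2)\}$ and $\yy\in\{2q,-2(q+d-2)\}$. That is,
\begin{equation}\label{eq:quad}
\xx^2=4\lambda-2(n-2)\xx,\qquad\yy^2=4\nu-2(d-2)\yy.
\end{equation}

We claim that for every polynomial $P$ there is a number $\av P$, depending only on $(l,q)$, with $\sum_i\theta_iP(\xx,\yy)(\theta_iY)=\av PY$. By \eqref{eq:quad} it is enough to check that
\[
\av1=1,\qquad\av\xx=\av\yy=0,\qquad\av{\xx\yy}=4\nu.
\]
The first three follow from $\sum\theta_i^2=1$. For the last, let $T_i=\yy(\theta_iY)$ and apply the round Laplacian to $\sum\theta_iT_i=0$. This gives
\[
\sum\theta_i\,\xx T_i=2\sum\nabla\theta_i\cdot\nabla T_i=2\diva\sum T_i\nabla\theta_i=-4\diva\nabla^VY=4\nu Y.
\]
Since $-2X_i=[L_H+2L_V,\theta_i]-Q\theta_i$, the operator $\sum_iX_i^*PX_i$ also acts on $\mathcal Y_{l,q}$ as a scalar. Pairing with $Y$ shows that this scalar is $\av{\ww P}$, where $\ww=(\xx+\yy)^2/4$.

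From \eqref{eq:quad} we compute
\begin{gather*}
\av\ww=\mu+4\nu,\qquad\av{\ww\xx\yy}=12\lambda\nu+4\nu^2+4(Q-2)^2\nu,\\
\av{\ww\xx}=-2(n-2)\mu-(6n+2d-16)\nu,\qquad\av{\ww\yy}=-(2n+6d-16)\nu,
\end{gather*}
and one more use of \eqref{eq:quad} gives $\av{\ww\xx^2}$ and $\av{\ww\yy^2}$. In terms of the increments $\hh:=L_H-\mu=\xx-\yy+p$ and $\vv:=L_V-\nu=\yy+e$, the result is
\begin{equation}\label{eq:mom}
\begin{gathered}
\av{\ww\hh}=-(Q-2)\mu,\qquad\av{\ww\vv}=e\mu-2(Q-4)\nu,\\
\av{\ww\hh^2}=4\mu^2+(Q-2)^2\mu,\qquad\av{\ww\hh\vv}=8\mu\nu+(Q-2)(2p\nu-e\mu),\\
\av{\ww\vv^2}=4\nu(\mu+4\nu)+e^2\mu+4\bigl((e-2)^2-p\bigr)\nu.
\end{gathered}
\end{equation}

\emph{Step 2: a single mode.} By Step 1 and \eqref{eq:X}, the form $\mathcal T$ splits along an orthonormal basis of joint eigenfunctions. It vanishes on radial functions. Let $u=f(r)Y$, with $Y$ normalized and $l\ge1$. Write $L=\Lambda+a(\hh+\kappa\vv)$ and $m_j=a^j\av{\ww(\hh+\kappa\vv)^j}$. Since $\sum X_i^2Y=-\av\ww Y$, expanding the square and integrating by parts gives
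\begin{align*}
\mathcal T(u)&=\int\bigl(-2m_1f(\Delta_rf-\Lambda f)+m_2f^2\bigr)dy=\int\bigl(2m_1(\partial_rf)^2-a^2Wf^2\bigr)dy,\\
a^2W&:=\Delta_rm_1-2\Lambda m_1-m_2.
\end{align*}
Put $t=1-\kappa\in[0,1)$ and $k=Q-2-\kappa e=n-3+et$. By \eqref{eq:mom} and \eqref{eq:range},
\[
m_1=-(Q-2)\mu a+\bigl(e\mu-2(Q-4)\nu\bigr)b=-a\bigl(k\mu+2(Q-4)\kappa\nu\bigr)\le-a.
\]
It thus suffices to show that $W\ge0$.

Direct differentiation gives $\Delta_ra=-2a^2D_a$ and $\Delta_rb=-2a^2D_b$, where
\[
D_a=n-4+(Q-2)t/\kappa,\qquad D_b=n-4+(Q-2)t+(e-3)t^2.
\]
These formulas include the flat case, where $t=0$. Substituting \eqref{eq:mom}, we find
\begin{equation}\label{eq:W}
W=2(k-2)\mu^2+2(k+2Q-16-2\kappa)\kappa\mu\nu+4(Q-8)\kappa^2\nu^2+c_1\mu+4c_2\nu,
\end{equation}
with
\[
c_1=2(Q-2)D_a-2eD_b-k^2,\qquad c_2=(Q-4)D_b-\kappa p(Q-2-\kappa)-\kappa^2(e-2)^2.
\]

\emph{Step 3: the sign.} Using $t/\kappa\ge t$, we get
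\[
c_1\ge(n-3)(n-5)+2(n-3)^2t-3e(e-2)t^2\ge0,
\]
because $n\ge5$ always, $n\ge8$ if $e=3$, and $n=16$ if $e=7$. If $d=1$, then $\nu=0$ and $k\ge2$, so $W\ge0$.

Let $d\ge2$. Then $n\ge8$, $k\ge5$ and $Q\ge8$. The first term of \eqref{eq:W} is at least $6\mu^2$, and the next two are nonnegative. Moreover $D_b\ge n-4$, and the terms subtracted in $c_2$ increase with $\kappa\in[0,1]$. Hence
\[
c_2\ge(Q-4)(e-3)-p-(e-2)^2=
\begin{cases}-3(p-1),&e=1,\ p\ge6,\\-(p+1),&e=3,\ p\ge4,\\39,&e=7,\ p=8.\end{cases}
\]
In each case \eqref{eq:numu} gives $4c_2\nu\ge-4\mu^2$. Thus $W\ge0$.
\end{proof}

Denote by $\mathcal M_t$ the mean over the sphere $\{|z|=t\}\subset\R^n$, and set $E=+\infty$ on $L^2\setminus H^2$.

\begin{lemma}\label{lem:mean}
There is $c>0$ such that, for all $u\in H^2(M)$ and $0<t\le1$,
\[
\mathcal M_tE(u^{g_z})\le E(u)-ct^2\osc(u).
\]
\end{lemma}
\begin{proof}
First let $u\in C_c^\infty(M\setminus\{o\})$. Since $\mathsf K$ acts on $M$ by isometries, $g\mapsto E(u^g)$ is a smooth function on $\mathsf G/\mathsf K$. Differentiating twice along the geodesics $s\mapsto gg_{sz}\mathsf K$, we see that its Laplacian at $g\mathsf K$ is $2\mathcal T(u^g)\le-2\osc(u^g)$.

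On each sphere, $\int|\partial_r(u-\bar u)|^2d\sigma$ is the squared distance of $\partial_ru$ from the constants. For $|z|\le1$ the Jacobians of the maps $g_z$ are bounded above and below, so $\osc(u^{g_z})\gtrsim\osc(u)$. The divergence theorem on balls of $\mathsf G/\mathsf K$ now gives the claim.

Since $n\ge5$, such functions are dense in $H^2(M)$. If $u_j\to u$ in $H^2$, then $u_j^g\to u^g$ in $L^2$, and $E$ is lower semicontinuous on $L^2$. The general case follows from Fatou's lemma.
\end{proof}

\subsection{Existence and symmetry of minimizers}
The next two lemmas hold for every $M$.

\begin{lemma}\label{lem:exist}
Up to isometries and subsequences, a minimizing sequence $u_j$ for $\Gamma_*(v)$ converges almost everywhere to a nonzero multiple of a minimizer.
\end{lemma}
\begin{proof}
By H\"older's inequality $\|u_j\|_{L^{\bar p}}\gtrsim1$. By \eqref{eq:sob} and Rellich's theorem, after applying isometries, $u_j\to u\ne0$ weakly in $H^2$, strongly in $H^1_{\rm loc}$ and almost everywhere. Fatou's lemma gives $|\{u\ne0\}|\le v$.

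The form $\mathcal Q=E-\Gamma_*(v)\|\cdot\|^2$ is nonnegative on the space of functions that vanish where $u_j$ does, and $\mathcal Q(u_j)\to0$. By the Cauchy--Schwarz inequality, $\mathcal Q(u_j,\xi u_j)\to0$ for every $0\le\xi\in C_c^\infty(M)$. In this expression $\int\xi|\Delta u_j|^2$ is lower semicontinuous and the other terms converge. So $\mathcal Q(u,\xi u)\le0$. Letting $\xi\uparrow1$ with bounded derivatives, we get $\mathcal Q(u)\le0$.
\end{proof}

\begin{lemma}\label{lem:radial}
If a minimizer $u$ for $\Gamma_*(v)$ is radial about $o$, then $u=\pm U$.
\end{lemma}
\begin{proof}
Let $F$ be the flux of $u$, let $S=\{y:u(y)\ne0\}$, and put $\tau(y)=|S\cap(0,y)|\le y$. Up to null sets, $\tau$ is a measure preserving bijection from $S$ to $(0,|S|)$. We have $F(0)=0$, and $F=\partial_yF=0$ almost everywhere off $S$. Hence $\tilde F\circ\tau=|F|$ defines a function $\tilde F\in H_0^1(0,|S|)\subset H^1_0(0,v)$. The radial function $\tilde u\in H_0^2(B)$ with flux $\tilde F$ has $E(\tilde u)=E(u)$, and
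\[
\tilde u(\tau(y))=\int_y^\infty\frac{|F|}{(I\circ\tau)^2}\ge\int_y^\infty\frac{|F|}{I^2}\ge|u(y)|.
\]
By minimality, equality holds on $S$ and $\tilde u=U$. Thus $|S|=v$ and $F\ne0$ almost everywhere on $S$. As $I$ is strictly increasing, $\tau(y)=y$ on $S$. So $S=(0,v)$ up to a null set, and Lemma \ref{lem:U} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Minimizers exist by Lemma \ref{lem:exist}. Let $u$ be one of them.

\emph{The spaces \eqref{eq:range}.} Suppose first that $\Gamma_*$ is differentiable at $v$. Choose $\Omega\supset\{u\ne0\}$ of volume $v$ and a point $x_0\in M$. The function
\[
x\mapsto\int_\Omega\bigl(\operatorname{dist}(x,\cdot)-\operatorname{dist}(x_0,\cdot)\bigr)
\]
is differentiable and tends to $+\infty$ at infinity. We take for $o$ a minimum point, that is, a geometric median of $\Omega$. Then $\int_\Omega\theta_i=0$ for all $i$.

Let $J_z(\theta)$ be the Jacobian of $g_z^{-1}$ on $S^{n-1}$. By \eqref{eq:X}, $J_z=1+Q\,z\cdot\theta+O(|z|^2)$. The function $\mathcal M_tJ_z$ is $\mathsf K$-invariant and has integral one, so it equals one. Now $u^{g_z}$ vanishes off a set of volume $v_z=\int_\Omega J_z$, and its squared norm is $N_z=\int u^2J_z$. For $|z|=t$ we therefore have
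\[
v_z=v+O(t^2),\qquad N_z=1+O(t),\qquad\mathcal M_tv_z=v,\qquad\mathcal M_tN_z=1.
\]
Consequently
\[
\mathcal M_tE(u^{g_z})\ge\mathcal M_t\bigl(\Gamma_*(v_z)N_z\bigr)=\Gamma_*(v)+o(t^2).
\]
Lemma \ref{lem:mean} forces $\osc(u)=0$. So $u-\bar u$ is independent of $r$, and being in $L^2(M)$ it vanishes. By Lemma \ref{lem:radial}, $u=\pm U$ and $\Gamma_*(v)=\Gamma(B)$.

The function $\Gamma_*$ is monotone, so this applies to almost every $v$. The simple eigenvalue $\Gamma(B)$ depends smoothly on $v$. By monotonicity, $\Gamma_*(v)=\Gamma(B)$ for all $v$. Hence $\Gamma_*$ is differentiable everywhere, and the argument applies to every $v$.

\emph{The spaces $\R^2$ and $\R^3$.} We follow Talenti \cite{T}. Let $v_\pm=|\{\pm u>0\}|$; by scaling, $v_++v_-=v$. Let $\Phi_+(y)$ be the integral over $(0,y)$ of the signed decreasing rearrangement of $-\Delta u$ on $\{u\ne0\}$. Then $\Phi_+(v)=0$. Put $\Phi_-(y)=\Phi_+(v-y)$ and $A_\pm(s)=|\{\pm u>s\}|$. The isoperimetric inequality, the coarea formula and the Cauchy--Schwarz inequality give, for almost every $s>0$,
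\[
I(A_\pm(s))^2\le\operatorname{Per}(\{\pm u>s\})^2\le-A_\pm'(s)\,\Phi_\pm(A_\pm(s)).
\]
So the decreasing rearrangements of $u_\pm$ are bounded by $w_\pm(y)=\int_y^{v_\pm}\Phi_\pm/I^2$. The $w_\pm$ are radial functions on balls of volumes $v_\pm$. They vanish on the boundaries, they have equal flux there, and $\|\Delta w_+\|^2+\|\Delta w_-\|^2=E(u)$.

The two-ball theorem of \cite{AB} states that, for $n=2,3$ and $v_\pm>0$, every nonzero radial pair with these boundary conditions satisfies
\[
\|\Delta w_+\|^2+\|\Delta w_-\|^2>\Gamma(B)\bigl(\|w_+\|^2+\|w_-\|^2\bigr).
\]
Since $E(u)\le\Gamma(B)$, we may thus assume $v_-=0$. Then $w_+\in H_0^2(B)$, so $E(u)=\Gamma(B)$ and $w_+$ equals the rearrangement of $u$. This forces equality in the isoperimetric inequality for almost every level. Up to a null set, $\{u>0\}$ is then an increasing union of balls, hence a ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
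Let $\varepsilon$ be given by Theorem \ref{thm:local}. Since $\alpha\le2v$, it suffices to show that $\Gamma(\Omega)-\Gamma(B)$ has a positive lower bound on the sets of volume $v$ with $\alpha(\Omega)>\varepsilon$. If it does not, then by Theorem \ref{thm:global} there are such sets $\Omega_j$ and a minimizing sequence $u_j$ for $\Gamma_*(v)$ with $u_j=0$ off $\Omega_j$. By Lemma \ref{lem:exist} and Theorem \ref{thm:global}, up to isometries and subsequences, $u_j$ converges almost everywhere to a nonzero multiple of $U$. Since $U>0$ in $B$, we get $|B\setminus\Omega_j|\to0$. Hence $\alpha(\Omega_j)\to0$, a contradiction.
\end{proof}

\end{document}
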